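\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Random Quantum Circuits on $n$ qubits mix in $4^n/9$ steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

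\begin{abstract}
A random quantum circuit is a random walk on $\SU(2^n)$ driven by Haar-distributed two-qubit gates. Its moments are well understood, but the number of gates needed for its whole law to approach Haar measure in total variation has remained open. We show that this number is $(1+o(1))\,4^n/9$, with cutoff, both for the one-dimensional brickwork circuit and for the all-to-all circuit. Thus the circuit mixes as soon as a count of parameters allows it to. The proof rests on an integration by parts that resembles, at the infinitesimal level, the non-Markovian coupling that Pillai and Smith \cite{PS17} used for Kac's walk on the sphere.
\end{abstract}

\maketitle

\section{Introduction}

In 2003, Emerson, Weinstein, Saraceno, Lloyd and Cory \cite{EWSLC} proposed long products of random local gates as a substitute for Haar-distributed unitary matrices. In the form that is now standard, a \textit{random quantum circuit} on $n$ qubits is a random walk
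\begin{equation}\label{EqWalk}
U_m=g_1g_2\cdots g_m
\end{equation}
on the group $G=\SU(2^n)$. The gate $g_t$ acts on a pair $e_t$ of qubits by an independent Haar-distributed element of $\SU(4)$, and acts trivially on the other qubits. We consider the two usual ways of choosing the pairs.
\begin{itemize}
\item In the \textit{brickwork} circuit, the pairs run through the layer $\{1,2\},\{3,4\},\ldots$, then through the layer $\{2,3\},\{4,5\},\ldots$, and then repeat.
\item In the \textit{all-to-all} circuit, the pairs are independent and uniformly distributed.
\end{itemize}
In both cases we divide the gates into consecutive \textit{rounds} of $n-1$ gates. Inversion preserves Haar measure, so it does not matter whether \eqref{EqWalk} is written from left to right or from right to left. These walks are basic models for chaotic quantum dynamics, and the speed at which they come to resemble Haar measure underlies their use in quantum information.

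Write $\mu$ for Haar measure on $G$ and $\mathcal{L}(Z)$ for the law of a random variable $Z$. The total variation distance is $\|\nu_1-\nu_2\|_{\TV}=\sup_A|\nu_1(A)-\nu_2(A)|$. The quantity $\|\mathcal{L}(U_m)-\mu\|_{\TV}$ is non-increasing in $m$, and is unchanged if the walk is started from another point of $G$. For $0<\delta<1$, set
\[
\tau(\delta)=\min\{m:\|\mathcal{L}(U_m)-\mu\|_{\TV}<\delta\}.
\]

We prove the following.

\begin{thm}\label{MainThm}
Consider either the brickwork or the all-to-all circuit. If $m<(4^n-3n-1)/9$, then
\begin{equation}\label{EqLower}
\|\mathcal{L}(U_m)-\mu\|_{\TV}=1.
\end{equation}
If $C>\frac19$ is fixed and $m(n)\geq C\,4^n$ for all $n$, then
\begin{equation}\label{EqUpper}
\lim_{n\to\infty}\|\mathcal{L}(U_{m(n)})-\mu\|_{\TV}=0.
\end{equation}
\end{thm}

In particular $\tau(\delta)=(1+o(1))4^n/9$ for every fixed $\delta$, so both walks exhibit \textit{cutoff}. For the brickwork circuit the transition occurs after $(\frac29+o(1))4^n/n$ layers. Confining the gates to a line therefore costs nothing at leading order. Equation \eqref{EqLower} is the familiar parameter count \cite{SMB}; the new statement is \eqref{EqUpper}. We do not determine the width of the cutoff window.

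\subsection{Relationship to Prior Work}
Convergence of random circuits to Haar measure for fixed $n$ was studied by Emerson, Livine and Lloyd \cite{ELL}. Most quantitative work since then concerns moments, beginning with Harrow and Low \cite{HL}. Brand\~ao, Harrow and Horodecki \cite{BHH} adapted Oliveira's coupling \cite{Oli} to obtain a Wasserstein contraction at an exponentially small rate, and Haferkamp \cite{Haf} improved such estimates. Spectral gaps that are uniform over all representations and inverse polynomial in $n$ were obtained in \cite{CHHLMT}. Recently Baer and Haah \cite{BH} proved a constant gap for the brickwork circuit, and we use their theorem. Equidistribution on balls in $G$ is treated in \cite{OKHH}, and total variation convergence of a single output probability in \cite{SH}.

None of these results bounds $\tau(\delta)$, since each is compatible with the law of the circuit being singular. Haferkamp, Faist, Kothakonda, Eisert and Yunger Halpern \cite{HFKEY} showed that the set of reachable unitaries has full dimension after $4^nn^{O(1)}$ gates, which removes the singularity but gives no rate. We borrow from them the device of testing the rank of a Jacobian at a Clifford circuit. We know of no earlier quantitative upper bound on $\tau(\delta)$.

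The closest results in method concern Kac's walk. The non-Markovian coupling of \cite{Smi,PS17} was carried over to $\mathrm{SO}(n)$ in \cite{PS18}. It was then recast in \cite{PS26} in terms of a Malliavin covariance matrix, giving a bound of order $n^2\log n$. Liu \cite{Liu} and Jiang \cite{Jia} removed the logarithm, leaving an unspecified constant multiple of the dimension. Kac's walk chooses its direction uniformly from a basis of the Lie algebra. A circuit has direct access to only $O(n^2)$ of the $4^n-1$ directions.

Our matrix $M$ below is a preconditioned form of the covariance matrix of \cite{PS26}. Integration by parts against its inverse is the classical device of Malliavin \cite{Mal}. Passing from there to entropy by a log-Sobolev inequality is also standard, and we believe that it is used in \cite{Liu} as well. The main new ingredients are the cancellation in Lemma \ref{LemmaIdeal} and the sharp count of directions in Lemma \ref{LemmaRank}.

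\section{Technical Overview}

Set $D=2^n$ and $N=D^2-1=\dim G$. We give $\g=\mathfrak{su}(D)$ the inner product $\ip{a}{a'}=D^{-1}\tr(a^*a')$ and the norm $|a|$. The matrices $iP$, for $P$ a non-identity Pauli string, form an orthonormal basis $\mathcal{P}$. The \textit{weight} of $iP$ is the number of qubits on which $P$ acts nontrivially. If $\|a\|_\infty$ is the operator norm of the matrix $a$, then
\begin{equation}\label{EqBracket}
|[a,x]|\leq 2\|a\|_\infty|x|,\qquad \|a\|_\infty\leq\sqrt{D}\,|a|.
\end{equation}
For a linear map $X$ between Euclidean spaces, $\|X\|$ and $\|X\|_2$ are the operator and Hilbert--Schmidt norms. We write $\Ad(g)x=gxg^{-1}$ and $\ad(a)x=[a,x]$. The adjoint representation is absolutely irreducible, so
\begin{equation}\label{EqSchur}
\int \Ad(g)X\Ad(g)^{\top}d\mu(g)=\frac{\tr X}{N}\,I .
\end{equation}
For $A\in\g$, let $\nabla_A\varphi(U)=\frac{d}{du}\varphi(e^{uA}U)|_{u=0}$. Let $\Ent(\nu)$ be the relative entropy of $\nu$ with respect to $\mu$.

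Each Pauli string other than the identity anticommutes with $D^2/2$ Pauli strings. The Ricci curvature of $G$ is therefore $\frac14\sum_{a'\in\mathcal{P}}|[a,a']|^2=D^2/2$ in every unit direction $a$. By the Bakry--\'Emery criterion and Herbst's argument (see \cite[Chapter 5]{BGL}), every smooth positive probability density $f$ and every $L$-Lipschitz function $F$ satisfy
\begin{equation}\label{EqLSI}
\Ent(f\mu)\leq \frac{1}{D^2}\int\frac{|\nabla f|^2}{f}\,d\mu,\qquad
\mu\Big(\Big|F-\int F\,d\mu\Big|\geq x\Big)\leq 2e^{-D^2x^2/(4L^2)}.
\end{equation}

The next statement takes the place of the usual coupling inequality.

\begin{lemma}[Infinitesimal Coupling Lemma]\label{LemmaCoup}
Let $U\in G$, $\chi\in[0,1]$ and $Y\in\g$ be random variables with $\E\chi^2\geq\frac12$. Suppose that
\begin{equation}\label{EqIBP}
\E[\chi^2\,\nabla_A\varphi(U)]=-\E[\chi\,\varphi(U)\ip{Y}{A}]
\end{equation}
for all $A\in\g$ and all smooth $\varphi$. Then the probability measure $\nu=\E[\chi^2;U\in\cdot\,]/\E\chi^2$ satisfies
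\[
\|\mathcal{L}(U)-\nu\|_{\TV}\leq 1-\E\chi^2,\qquad \Ent(\nu)\leq 2D^{-2}\,\E|Y|^2 .
\]
\end{lemma}

\begin{proof}
The first bound holds because $\mathcal{L}(U)\geq(\E\chi^2)\nu$. By \eqref{EqIBP} and Cauchy--Schwarz, any smooth functions $(\varphi_a)_{a\in\mathcal{P}}$ satisfy
\[
\int\sum_a\nabla_a\varphi_a\,d\nu\leq\big(2\,\E|Y|^2\big)^{1/2}\Big(\int\sum_a\varphi_a^2\,d\nu\Big)^{1/2}.
\]
Right translations commute with $\nabla_a$. By Jensen's inequality, the same bound therefore holds for the convolution $f\mu$ of $\nu$ on the right with a heat kernel. Taking $\varphi_a=-\nabla_a\log f$ gives $\int|\nabla f|^2/f\,d\mu\leq2\,\E|Y|^2$. Now apply \eqref{EqLSI}, let the time of the heat kernel tend to zero, and use the lower semicontinuity of entropy.
\end{proof}

The proof has a non-Markovian phase and a contracting phase; similar phases appear in \cite{PS17}, in the opposite order. The first phase uses $(1+O(\eps))N/9$ gates. We reveal all of them and compute a deformation of the gates that exactly cancels a given infinitesimal discrepancy by the final time. Lemma \ref{LemmaCoup} then shows that, outside an event of small probability, the entropy of the circuit is polynomial in $n$. In the second phase the spectral gap removes this entropy, using polynomially many further gates.

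\subsection{Structure of the Paper}
Section \ref{SecCont} contains the contraction estimates and counts the directions supplied by a short circuit. Section \ref{SecCoup} constructs the coupling and bounds its cost. Theorem \ref{MainThm} is proved in Section \ref{SecMain}.

\subsection{Informal Discussion of Looking Ahead}
Suppose that two copies of the walk differ by a small amount $A\in\g$. A Markovian coupling can adjust the current gate to cancel the component of $A$ along the few directions which that gate controls. This shrinks the discrepancy by a fraction of order $1/N$ per step and does not make it vanish.

An alternative, which also appears in \cite{PS17}, is to fix the final time and reveal the updates in advance. One can then work out which discrepancies the future is able to absorb, and leave those alone. For Kac's walk on the sphere this information is carried by a sequence of partitions. For a circuit it is carried by the span of the directions of the gates, transported to a common frame. Once this span is all of $\g$, we can cancel $A$ exactly by solving a linear system.

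The price is that the adjustment to each gate depends on all the other gates, so the deformation does not preserve their law. This failure is measured by the divergence of a vector field. Estimating the divergence term by term gives an entropy bound of order $N$, up to powers of $n$, which is too weak for the second phase. However, the main part of the divergence is a sum over pairs of blocks of gates, weighted by which block comes first. We show that the blocks behave as if they were arranged in random order, and this saves the factor $N$.

\section{Contraction and Dimension Estimates}\label{SecCont}

We use the following theorem.

\begin{theorem}[Baer and Haah \cite{BH}]\label{ThmGap}
There is a constant $\lambda<1$ with the following property. For all large $n$ and every finite-dimensional unitary representation $\rho$ of $G$, the product $C$ of one round of the brickwork circuit satisfies $\|\E\rho(C)-\int\rho\,d\mu\|\leq\lambda$.
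\end{theorem}

\begin{lemma}[Contraction]\label{LemmaGap}
There is a constant $c>0$ such that, in both models and for all large $n$, the product $C$ of $t$ rounds satisfies
\begin{equation}\label{EqGap}
\Big\|\E\rho(C)-\int\rho\,d\mu\Big\|\leq e^{-ct/n}
\end{equation}
for every finite-dimensional unitary representation $\rho$. Moreover, if $\Ent(\nu)\leq h$ with $h\geq1$, if $U\sim\nu$ is independent of $C$, and if $t\geq n^3h$, then
\begin{equation}\label{EqFinish}
\|\mathcal{L}(UC)-\mu\|_{\TV}\leq n^{-1}+2e^{2nh-cn^2h}.
\end{equation}
\end{lemma}

\begin{proof}
For the brickwork circuit, \eqref{EqGap} follows from Theorem \ref{ThmGap}. For the all-to-all circuit we may assume that $\rho$ has no invariant vector. Let $P_e$ be the projection onto the vectors fixed by all gates on the pair $e$. For a unit vector $\psi$ and the pairs $e_1,\ldots,e_{n-1}$ of a brickwork round,
\[
1-\lambda\leq\|\psi-P_{e_1}\cdots P_{e_{n-1}}\psi\|\leq\sum_i\|\psi-P_{e_i}\psi\|.
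\]
Hence $\sum_i\ip{\psi}{(I-P_{e_i})\psi}\geq(1-\lambda)^2/(n-1)$. This holds for every ordering of the qubits. Averaging over the orderings shows that the mean of $P_e$ over all pairs has norm at most $1-(1-\lambda)^2/(n-1)^2$, and \eqref{EqGap} follows.

If $f$ is the density of $\nu$, then $\int f\log_+f\,d\mu\leq 2h$, and so $\nu(f>e^{2nh})\leq1/n$. Conditioning $\nu$ on the complementary set gives a density bounded by $2e^{2nh}$. By the Peter--Weyl theorem, \eqref{EqGap} also holds in $L^2(G)$. This proves \eqref{EqFinish}.
\end{proof}

\begin{defn}[Directions of a Circuit]\label{DefDir}
Consider a circuit $g_1\cdots g_b$. An \textit{index} is a pair $\alpha=(t,a)$, where $1\leq t\leq b$ and $a$ is one of the nine elements of $\mathcal{P}$ of weight two supported on $e_t$. Let $\partial_\alpha$ denote differentiation along $g_t\mapsto e^{ua}g_t$ at $u=0$. Then
\[
\partial_\alpha(g_1\cdots g_b)=w_\alpha\,g_1\cdots g_b,\qquad w_\alpha=\Ad(g_1\cdots g_{t-1})a .
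\]
Let $J:\mathbb{R}^{9b}\to\g$ be the map with columns $w_\alpha$.
\end{defn}

Note that $|w_\alpha|=\|w_\alpha\|_\infty=1$. Also, $\partial_{\alpha'}w_\alpha$ is either $[w_{\alpha'},w_\alpha]$ or $0$, so it has norm at most $2$. The constant in Theorem \ref{MainThm} comes from the next lemma.

\begin{lemma}[Nine Directions per Gate]\label{LemmaRank}
For every $\eps\in(0,1)$ there is $\eta>0$ such that the following holds in both models. Fix an integer $\ell\geq1$, and consider a circuit of $n^\ell$ rounds, with $b$ gates in all. For all large $n$, the expected number of eigenvalues of $JJ^\top$ in $[\eta,\infty)$ is at least $(1-\eps)9b$.
\end{lemma}

\begin{proof}
We use the fact that a symmetric matrix $\Gamma$ has at most $4\|\Gamma-I\|_2^2$ eigenvalues below $\frac12$.

\textbf{All-to-all circuit.} It suffices to show that $\E\|J^\top J-I\|_2^2=O(b/n)$. The nine directions of a single gate are orthonormal. For $s<t$ we have $\ip{w_{(s,a)}}{w_{(t,a')}}=\ip{O_t}{a'}$, where $O_t=\Ad(g_{t-1}^{-1}\cdots g_s^{-1})a$.

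By Schur's lemma, the expected squared coefficients of $O_t$ in the basis $\mathcal{P}$ form the law of a Markov chain on Pauli strings (see also \cite{HL}). This chain chooses a pair of qubits and, unless the string is the identity on that pair, resamples it there from the $15$ non-identity values. Let $k_t$ be the weight of the string at time $t$. Since $e_t$ is independent of $O_t$,
\[
\E\sum_{a'}\ip{O_t}{a'}^2=\P[k_t=2]\Big/\binom n2 ,
\]
where the sum is over the nine elements of weight two on $e_t$.

From weight $k$ the chain moves up with probability $u_k=\frac35k(n-k)/\binom n2$ and down with probability $\frac15k(k-1)/\binom n2$. For $k\leq n/2$, the second probability is at most $u_k/3$, and $u_k\geq6/(5n)$. Thus, for $t>s$,
\[
\E\,2^{-k_{t+1}}\leq\Big(1-\frac1{5n}\Big)\E\,2^{-k_t}+2^{1-n/2}.
\]
It follows that $\sum_{s<t\leq b}\P[k_t=2]\leq10n+40nb\,2^{-n/2}$. Summing over the $9b$ indices $(s,a)$ proves the claim.

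\textbf{Brickwork circuit.} We first consider a \textit{window} of $L$ rounds, with $L$ fixed. It has $p_0=9L(n-1)$ directions, and we let $\Gamma$ be their Gram matrix.

Suppose that every gate in the window is the swap, multiplied by a phase so as to lie in $\SU(4)$. The labels of the qubits then travel at unit speed and turn round only at the ends of the line. Two labels that have crossed cannot cross again until both have turned round, which does not happen within the window when $n$ is large. The directions are therefore distinct elements of $\mathcal{P}$, and $\det\Gamma=1$ at this point.

For general gates and $s\leq t$, the entry $\ip{a}{\Ad(g_s\cdots g_{t-1})a'}$ of $\Gamma$ has degree at most two in the real coordinates of each gate. It involves only gates within distance $2L+2$ of $e_t$. The entries involving a given gate thus lie in the union of $O(L^2)$ rows and $O(L^2)$ columns. So $\det\Gamma$ has degree $O(L^2)$ in each gate.

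We claim that a polynomial $f$ of degree $\Delta$ on $\SU(4)$ satisfies
\begin{equation}\label{EqMahler}
\int\log|f(g)|\,dg\geq\log\max|f|-C_0\Delta
\end{equation}
for an absolute constant $C_0$. After scaling and translating, we may assume that $\max|f|=|f(I)|=1$. By Weyl's integration formula, $g=hth^{-1}$, where $t$ has bounded density on the diagonal torus. For fixed $h$, the function $t\mapsto f(hth^{-1})$ is a trigonometric polynomial of degree at most $\Delta$ in each of three angles, with maximum modulus $1$. By Mahler's inequality \cite{Mah}, the mean of its log-modulus under Lebesgue measure is at least $-6\Delta\log2$. Since $\log|f|\leq0$, the claim follows.

Applying \eqref{EqMahler} to one gate at a time, starting from the swap circuit, gives $\E\log\det\Gamma\geq-C_Lp_0$. Since $\tr\Gamma=p_0$, the logarithms of the eigenvalues above $1$ sum to at most $p_0$. Therefore, for $\eta'<1$,
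\begin{equation}\label{EqWindow}
\E\,\#\{\text{eigenvalues of $\Gamma$ below }\eta'\}\leq\frac{(C_L+1)p_0}{\log(1/\eta')}.
\end{equation}

Now let $\delta=\eps/20$. Choose $L'$ with $\lambda^{L'}\leq\delta$, then $L\geq L'/\delta$, and then $\eta'$ so that \eqref{EqWindow} is at most $\delta p_0$. Our circuit contains $K=\lfloor n^\ell/(L+L')\rfloor$ windows separated by stretches of $L'$ rounds, and $Kp_0\geq(1-\delta-o(1))9b$. Let $\Pi_k$ be the spectral projection for $[\eta',\infty)$ of the sum of $w_\alpha w_\alpha^\top$ over window $k$. Then
\[
JJ^\top\succeq\eta'\sum_k\Pi_k,\qquad \E\tr\Pi_k\geq(1-\delta)p_0 .
\]
For $k<k'$, we can write $\tr(\Pi_k\Pi_{k'})=\tr(\Pi\Ad(C)\Pi'\Ad(C)^\top)$. Here $C$ is the product of the gates between the two windows, and $\Pi,\Pi'$ are projections of rank at most $p_0$ that are independent of $C$. By Theorem \ref{ThmGap} and \eqref{EqSchur},
\[
\E\tr(\Pi_k\Pi_{k'})\leq p_0^2/N+\delta^{k'-k}p_0 .
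\]
Choose an orthonormal basis for the range of each $\Pi_k$. The Gram matrix $\Gamma'$ of all these vectors has the same nonzero eigenvalues as $\sum_k\Pi_k$, and
\[
\E\|\Gamma'-I\|_2^2=\sum_{k\neq k'}\E\tr(\Pi_k\Pi_{k'})\leq(4\delta+o(1))Kp_0 .
\]
So $\sum_k\Pi_k$ has on average at least $(1-17\delta-o(1))Kp_0$ eigenvalues in $[\frac12,\infty)$. The lemma follows with $\eta=\eta'/2$.
\end{proof}

\begin{remark}
The proof of \eqref{EqUpper} uses the arrangement of the gates only through Lemmas \ref{LemmaGap} and \ref{LemmaRank}, and the fact that the rounds are independent and identically distributed.
\end{remark}

\section{Non-Markovian Coupling and Divergence Estimates}\label{SecCoup}

Throughout this section we fix $\eps\in(0,\frac1{10})$, take $\eta$ from Lemma \ref{LemmaRank}, and assume that $n$ is large. We write $x\lesssim y$ if $x\leq n^{C}y$ for a constant $C$ that depends only on $\eps$. With $\kappa=\lceil4/\eps\rceil$, define
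\begin{equation}\label{EqParams}
\begin{gathered}
z=n^{-\kappa},\quad \theta=n^{-\kappa-2},\quad d=n^{\kappa+7},\quad\Lambda=n^{\kappa+8},\quad s=n^{\kappa+10},\\
b=ns(n-1),\quad p=9b,\quad B=\lceil(1+5\eps)N/p\rceil .
\end{gathered}
\end{equation}
Thus $pB\leq2N$, and each of $1/z,1/\theta,d,\Lambda,s,p$ is $\lesssim1$.

\subsection{Non-Markovian Coupling}\label{SecDef}
The construction has four steps.
\begin{enumerate}
\item Cut the circuit into \textit{spacers} $S_j$ of $s$ rounds and \textit{blocks} $G_j$ of $ns$ rounds, and let
\[
U=S_1G_1S_2G_2\cdots S_BG_B .
\]
This uses $(1+5\eps+o(1))N/9$ gates. The spacers and the pairs $e_t$ are never changed.
\item Let $w_{j\alpha}$ and $\partial_{j\alpha}$ be the $p$ directions and derivatives of block $j$, as in Definition \ref{DefDir}. Set
\[
R_j=\Ad(S_1G_1\cdots S_{j-1}G_{j-1}S_j),\qquad v_{j\alpha}=R_jw_{j\alpha}.
\]
Then
\begin{equation}\label{EqDeriv}
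\partial_{j\alpha}U=v_{j\alpha}U,\qquad \partial_{j\alpha}R_l=\mathbf{1}_{l>j}\,\ad(v_{j\alpha})R_l .
\end{equation}
\item Let $J_j$ have columns $v_{j\alpha}$, and let $k_{j\alpha}$ be the columns of $J_j(J_j^\top J_j+\eta)^{-1}$. Set
\[
W_j=\sum_\alpha k_{j\alpha}v_{j\alpha}^\top=J_j(J_j^\top J_j+\eta)^{-1}J_j^\top,\qquad M=\sum_{j=1}^BW_j .
\]
The operator $W_j$ is symmetric, with $0\preceq W_j\preceq I$ and $\tr W_j\leq p$.
\item Where $M$ is invertible, define for each $A\in\g$ the vector field
\[
Z_A=\sum_{j,\alpha}\ip{k_{j\alpha}}{M^{-1}A}\,\partial_{j\alpha}
\]
on the space of gates of the blocks.
\end{enumerate}

By \eqref{EqDeriv},
\begin{equation}\label{EqCoalesce}
Z_AU=(MM^{-1}A)\,U=AU .
\end{equation}

\begin{remark}
Moving the gates along $Z_A$ for a short time $u$ replaces $U$ by $e^{uA}U$. A walk started at $e^{-uA}$ and driven by the deformed gates therefore meets the original walk exactly at the final time. The deformation of each gate depends, through $M^{-1}$, on the whole future of the circuit.
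\end{remark}

We record some deterministic facts. Let $E_j$ be the span of the vectors $v_{j\alpha}$ and $\partial_{j\alpha'}v_{j\alpha}$, so that $\dim E_j\leq2p^2$. The vectors $k_{j\alpha}$ and $\partial_{j\alpha}k_{j\alpha}$ lie in $E_j$, and so do the ranges of $W_j$ and $\partial_{j\alpha}W_j$. Since $\|J_j\|\leq\sqrt p$ and $\|\partial_{j\alpha}J_j\|\leq2\sqrt p$, we have
\begin{equation}\label{EqLocal}
|k_{j\alpha}|+|\partial_{j\alpha}k_{j\alpha}|+\|\partial_{j\alpha}W_j\|\lesssim1 .
\end{equation}
Let $M'$ be the sum of the orthogonal projections onto $E_1,\ldots,E_B$. By Cauchy--Schwarz,
\begin{equation}\label{EqFrame}
\Big|\sum_jx_j\Big|^2\leq\|M'\|\sum_j|x_j|^2\qquad\text{whenever }x_j\in E_j .
\end{equation}
Equations \eqref{EqDeriv}, \eqref{EqBracket} and \eqref{EqLocal} give
\begin{equation}\label{EqDM}
\partial_{j\alpha}M=\partial_{j\alpha}W_j+\sum_{l>j}\big(\ad(v_{j\alpha})W_l-W_l\ad(v_{j\alpha})\big),\qquad\|\partial_{j\alpha}M\|\lesssim1+\|M\| .
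\end{equation}
The fields $\partial_{j\alpha}$ preserve the product Haar measure on the gates. Differentiating the coefficients of $Z_A$, we obtain
\begin{equation}\label{EqDiv}
\dv Z_A=\ip{M^{-1}\Xi(M^{-1})}{A},\quad\text{where}\quad
\Xi(X)=\sum_{j,\alpha}\big(\partial_{j\alpha}k_{j\alpha}-(\partial_{j\alpha}M)Xk_{j\alpha}\big).
\end{equation}

\subsection{Bounds for the Coupling}
We must show that $M$ is invertible with high probability, and that $\Xi(M^{-1})$ is not too large.

We will compare the circuit with an \textit{ideal model}, in which the spacers are replaced by independent samples from $\mu$. Expectation in the ideal model is written $\Et$. In either model, let $\mathcal{F}_j$ be generated by $S_1,\ldots,S_j$ together with the gates and pairs of all the blocks.

\begin{lemma}[Effect of a Spacer]\label{LemmaSpacer}
The following hold both for the circuit and in the ideal model.
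\begin{enumerate}
\item If $0\preceq X\preceq I$ is $\mathcal{F}_0$-measurable, then
\[
\Big\|\E[R_jXR_j^\top\mid\mathcal{F}_{j-1}]-\frac{\tr X}{N}I\Big\|\leq N^{-3}.
\]
\item Let $\Pi=R_j\Pi^0R_j^\top$, where $\Pi^0$ is an $\mathcal{F}_0$-measurable projection of rank at most $p$. Let $0\preceq Q\preceq I$ be $\mathcal{F}_{j-1}$-measurable. Given $\mathcal{F}_{j-1}$, with probability at least $1-N^{-3}$,
\[
\Big\|\Pi Q\Pi-\frac{\tr Q}{N}\Pi\Big\|\leq N^{-1/10}.
\]
\item We have $\E e^{\|M\|}\leq e^8N$ and $\E e^{\|M'\|}\leq e^{16p}N$. In particular, all fixed moments of $\|M\|$ and $\|M'\|$ are at most polynomial in $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $R_j=R\Ad(S_j)$, where $R$ is orthogonal and $\mathcal{F}_{j-1}$-measurable. Part (1) follows from \eqref{EqSchur} and \eqref{EqGap}, since $\|X\|_2\leq\sqrt N$.

For (2), let $w,w'$ belong to an orthonormal basis of the range of $\Pi^0$. Let
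\[
f(S)=\ip{\Ad(S)w}{Q'\Ad(S)w'},\qquad Q'=R^\top QR-\frac{\tr Q}{N}I .
\]
Under $\mu$ this function has mean zero, and it is $4\sqrt D$-Lipschitz by \eqref{EqBracket}. Hence \eqref{EqLSI} gives $\int f^{40}d\mu=O(D^{-20})=O(N^{-10})$. The function $f^{40}$ is a matrix coefficient of a unitary representation, between vectors of norms at most $N^{20}$ and $1$. So \eqref{EqGap} gives $\E[f(S_j)^{40}\mid\mathcal{F}_{j-1}]=O(N^{-10})$ as well. By Markov's inequality and a union bound, all of the at most $p^2$ entries $f(S_j)$ are bounded by $N^{-1/8}$, except with probability $O(p^2N^{-5})$. This proves (2).

For (3) we follow Ahlswede and Winter \cite{AW}. Let $X_j$ be $W_j$ or the projection onto $E_j$, and let $r$ be $p$ or $2p^2$ accordingly. Since $e^{X_j}\preceq I+2X_j$, part (1) gives $\E[e^{X_j}\mid\mathcal{F}_{j-1}]\preceq(1+4r/N)I$. Repeated use of the Golden--Thompson inequality $\tr e^{X+X'}\leq\tr(e^Xe^{X'})$ now yields $\E\tr e^{\sum_jX_j}\leq Ne^{4rB/N}$.
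\end{proof}

The next lemma says that the future can absorb every discrepancy. It plays the part that connectivity of a random graph plays in \cite{PS17}.

\begin{lemma}[Spanning]\label{LemmaSpan}
For the circuit, $\P[\lambda_{\min}(M)\geq2\theta]\to1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the spectral projection of $J_jJ_j^\top$ for $[\eta,\infty)$, and let $r_j$ be its rank. Then $W_j\succeq\frac12\Pi_j$. The $r_j$ are i.i.d., $\mathcal{F}_0$-measurable and bounded by $p$, and their mean is at least $(1-\eps)p$ by Lemma \ref{LemmaRank}. Let $B_1=\lceil(1+3\eps)N/p\rceil$. By Chebyshev's inequality, we may assume that
\[
\sum_{j\leq B_1}r_j\geq(1+\eps)N,\qquad\sum_{j>B_1}r_j\geq\eps N .
\]

\textbf{The first $B_1$ blocks leave few small eigenvalues.} Let
\[
M_j=\sum_{l\leq j}\Pi_l,\qquad Q_j=z(M_j+z)^{-1},\qquad q_j=\frac{\tr Q_j}{N}.
\]
The sequence $q_j$ is non-increasing. By Lemma \ref{LemmaSpacer}(2), with probability tending to one,
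\[
\Pi_jQ_{j-1}\Pi_j\succeq(q_{j-1}-N^{-1/10})\Pi_j\qquad\text{for all }j\leq B_1 .
\]
Suppose that this holds and that $q_{B_1}\geq n^{-2}$. Then
\[
\det\Big(I+\frac{M_{B_1}}z\Big)=\prod_{j\leq B_1}\det\Big(I+\frac{\Pi_jQ_{j-1}\Pi_j}{z}\Big)\geq(2n^2z)^{-(1+\eps)N}.
\]
Since $\tr M_{B_1}\leq2N$, the left side is at most $(3/z)^N$ by the AM--GM inequality. This gives $z^{-\eps}\leq3(2n^2)^{1+\eps}$, contradicting $z^{-\eps}\geq n^4$. So $q_{B_1}<n^{-2}$ with probability tending to one. On this event, the spectral subspace $H$ of $M_{B_1}$ for $[0,z]$ has dimension at most $2N/n^2$.

\textbf{The other blocks cover $H$.} Condition on $\mathcal{F}_{B_1}$, assume that $0<\dim H\leq2N/n^2$, and let $\Pi_H$ be the projection onto $H$. For $j>B_1$, let $T_j$ be the operator $\Pi_H\Pi_j\Pi_H$ on $H$ if its norm is at most $3/n^2$, and let $T_j=0$ otherwise. Since $\|\Pi_H\Pi_j\Pi_H\|=\|\Pi_j\Pi_H\Pi_j\|$, parts (1) and (2) of Lemma \ref{LemmaSpacer} give
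\[
\E[T_j\mid\mathcal{F}_{j-1}]\succeq(r_j/N-2N^{-3})I_H .
\]
With $u=n^2/3$ we have $e^{-uT_j}\preceq I_H-\frac u2T_j$. The Golden--Thompson inequality then gives
\[
\E\Big[\tr e^{-u\sum_jT_j}\;\Big|\;\mathcal{F}_{B_1}\Big]\leq2Ne^{-u\eps/2}.
\]
Hence $\sum_jT_j\succeq\frac\eps4I_H$, except with probability $2Ne^{-\eps n^2/12}=o(1)$.

\textbf{Conclusion.} By Lemma \ref{LemmaSpacer}(3), we may also assume that $\|M\|\leq2n$, so that $\|M_B\|\leq4n$. Write $x\in\g$ as $x'+x''$ with $x'\in H$ and $x''\perp H$. Then
\[
z|x''|^2\leq\ip{x}{M_Bx},\qquad\frac\eps4|x'|^2\leq\ip{x'}{M_Bx'}\leq2\ip{x}{M_Bx}+8n|x''|^2 .
\]
So $\lambda_{\min}(M)\geq\frac12\lambda_{\min}(M_B)\geq\eps z/(100n)$, which exceeds $2\theta$ for large $n$.
\end{proof}

To bound the divergence, we replace $M^{-1}$ by a polynomial in $M$. Let $\mathsf{T}_d$ be the Chebyshev polynomial of degree $d$, and define
\[
q(x)=\mathsf{T}_d\Big(\frac{\Lambda+\theta-2x}{\Lambda-\theta}\Big)\Big/\mathsf{T}_d\Big(\frac{\Lambda+\theta}{\Lambda-\theta}\Big),\qquad h(x)=\frac{1-q(x)}{x}.
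\]
Since $q(0)=1$, the function $h$ is a polynomial. We claim that
\begin{equation}\label{EqCheb}
|h(x)-x^{-1}|\leq2\theta^{-1}e^{-n^2}\ \text{ on }[\theta,\Lambda],\qquad|h(x)|\leq d\,e^{4x/n}\ \text{ on }[0,\infty).
\end{equation}
The first bound holds because the denominator of $q$ is at least $\frac12e^{d\sqrt{\theta/\Lambda}}=\frac12e^{n^2}$. For the second, note that $|q|\leq1$ on $[0,\Lambda]$. Markov's inequality for derivatives of polynomials then gives $|h|\leq2d^2/\Lambda\leq d$ on $[0,\Lambda]$. For $x>\Lambda$, the extremal property of Chebyshev polynomials gives $|h(x)|\leq d(4x/\Lambda)^d\leq d\,e^{4x/n}$. Finally, since $|h|\leq d$ on $[0,1]$, the coefficients of $h$ are at most $e^{O(d)}$. See \cite{Riv} for these facts.

The following is the main estimate of the paper.

\begin{lemma}[Cancellation in the Ideal Model]\label{LemmaIdeal}
We have $\Et\,|\Xi(h(M))|^2\lesssim N$.
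\end{lemma}

\begin{proof}
Write $X=h(M)$. This operator is symmetric and commutes with $M$. For a linear operator $Y$ on $\g$, define
\[
\beta(Y)=\sum_{a\in\mathcal{P}}[a,Ya].
\]
Then $\beta(xv^\top)=[v,x]$. Hence $\beta(Y^\top)=-\beta(Y)$, and $\beta$ vanishes on symmetric operators. Also, $\beta(YW_j)=\sum_\alpha[v_{j\alpha},Yk_{j\alpha}]$. Since $\|v_{j\alpha}\|_\infty=1$, \eqref{EqBracket} gives
\begin{equation}\label{EqBeta}
|\beta(YW_j)|^2\leq4p\sum_\alpha|Yk_{j\alpha}|^2\lesssim\|Y\|^2 .
\end{equation}
By \eqref{EqDM}, we have $\Xi(X)=\sum_j\xi_j-\sum_{j<l}F_{jl}$, where
\[
\xi_j=\sum_\alpha\big(\partial_{j\alpha}k_{j\alpha}-(\partial_{j\alpha}W_j)Xk_{j\alpha}\big),\qquad F_{jl}=\beta(W_lXW_j)-W_l\,\beta(XW_j).
\]
We use the last formula to define $F_{jl}$ for all $1\leq j,l\leq B$. This array has four properties.
\begin{enumerate}
\item \textit{Its total is zero:} $\sum_{j,l}F_{jl}=\beta(MXM)-M\beta(XM)=0$.
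\item \textit{Its diagonal is local:} $F_{jj}=-W_j\beta(XW_j)$ lies in $E_j$, and $|F_{jj}|\lesssim\|X\|$.
\item \textit{Its row and column sums are small:} we have
\[
\sum_lF_{jl}=\beta(MXW_j)-M\beta(XW_j),\qquad\sum_lF_{lj}=\beta(W_jXM)=-\beta(MXW_j).
\]
By \eqref{EqBeta}, both have norm $\lesssim\|M\|\|X\|$.
\item \textit{Its rows are square-summable:} $\sum_l|F_{jl}|^2\lesssim\|M\|\|X\|^2$. This follows from \eqref{EqBeta} and the bound $\sum_l|W_lx|^2\leq\ip{x}{Mx}$.
\end{enumerate}
Let $H_{jl}=F_{jl}-F_{lj}$. By property (1),
\begin{equation}\label{EqSplit}
\Xi(X)=\sum_j\Big(\xi_j+\frac12F_{jj}\Big)-\frac12\sum_{j<l}H_{jl}.
\end{equation}
The $j$th term of the first sum lies in $E_j$ and has norm $\lesssim1+\|X\|$. By \eqref{EqFrame}, the squared norm of this sum is $\lesssim B\|M'\|(1+\|X\|)^2$.

For the second sum we use exchangeability. In the ideal model, $R_1,\ldots,R_B$ are i.i.d.\ and independent of the blocks. So the pairs $(R_j,\text{block }j)$ are i.i.d. The vector $H_{jl}$ is a fixed function of pair $j$, pair $l$ and $M$, and $M$ is a symmetric function of all the pairs. Let $\pi$ be an independent uniform permutation of $\{1,\ldots,B\}$, and let $\sigma_{jl}$ be the sign of $\pi(l)-\pi(j)$. Since $H$ is antisymmetric, $\sum_{j<l}H_{jl}$ has the same law as $\sum_{j<l}\sigma_{jl}H_{jl}$.

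The signs of disjoint pairs are uncorrelated, and $\E[\sigma_{jl}\sigma_{jl'}]=\frac13$ for distinct $j,l,l'$. Averaging over $\pi$ alone, as in the computation of the variance of Kendall's rank correlation, we obtain
\[
\E_\pi\Big|\sum_{j<l}\sigma_{jl}H_{jl}\Big|^2=\frac13\sum_{j<l}|H_{jl}|^2+\frac13\sum_j\Big|\sum_lH_{jl}\Big|^2\lesssim B(1+\|M\|)^2\|X\|^2,
\]
where the last step uses properties (3) and (4). Altogether,
\[
\Et\,|\Xi(X)|^2\lesssim N\,\Et\Big[(1+\|X\|)^2\big(\|M'\|+(1+\|M\|)^2\big)\Big].
\]
By \eqref{EqCheb}, Jensen's inequality and Lemma \ref{LemmaSpacer}(3),
\[
\Et\|X\|^4\leq d^4\,\Et\,e^{16\|M\|/n}\leq d^4(e^8N)^{16/n}\lesssim1 .
\]
Cauchy--Schwarz and the moment bounds in Lemma \ref{LemmaSpacer}(3) finish the proof.
\end{proof}

\begin{lemma}[Cost of the Coupling]\label{LemmaCost}
For the circuit,
\[
\E\big[\,|\Xi(M^{-1})|^2;\ \lambda_{\min}(M)\geq\theta\,\big]\lesssim N .
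\]
\end{lemma}

\begin{proof}
Condition on the blocks. Each of $v_{j\alpha}$, $k_{j\alpha}$ and $\partial_{j\alpha}k_{j\alpha}$ is $R_j$ applied to a fixed vector of norm $\lesssim1$. Each of $W_j$ and $\partial_{j\alpha}W_j$ is the conjugate by $R_j$ of a fixed operator of norm $\lesssim1$. So \eqref{EqDM} and \eqref{EqDiv} express $|\Xi(h(M))|^2$ as a polynomial in the entries of $R_1,\ldots,R_B$ in the basis $\mathcal{P}$. Each term involves $O(d)$ matrix multiplications and summations, over index sets of size at most $N$. The absolute values of the coefficients of this polynomial therefore sum to at most $N^{O(d)}$.

A monomial is a matrix entry of a tensor product $R_{j_1}\otimes\cdots\otimes R_{j_r}$. Let $\rho_l$ be the representation that acts by $\Ad$ on the factors $i$ with $j_i\geq l$, and trivially on the others. Then
\[
R_{j_1}\otimes\cdots\otimes R_{j_r}=\rho_1(S_1)\rho_2(G_1)\,\rho_2(S_2)\rho_3(G_2)\cdots\rho_B(S_B).
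\]
The spacers are independent, so we may replace them by Haar-distributed elements one at a time. By \eqref{EqGap}, the expectation of the monomial changes by at most $Be^{-cs/n}=Be^{-cn^2d}$ in total. Since $N^{O(d)}=e^{O(nd)}$, Lemma \ref{LemmaIdeal} gives
\begin{equation}\label{EqTransfer}
\E\,|\Xi(h(M))|^2\leq\Et\,|\Xi(h(M))|^2+1\lesssim N .
\end{equation}

It remains to return to $M^{-1}$. If the spectrum of $M$ lies in $[\theta,\Lambda]$, then \eqref{EqDM}, \eqref{EqDiv} and \eqref{EqCheb} give
\[
|\Xi(M^{-1})-\Xi(h(M))|\lesssim Ne^{-n^2}.
\]
The event $\{\|M\|>\Lambda\}$ has probability at most $e^8Ne^{-\Lambda}$ by Lemma \ref{LemmaSpacer}(3). On this event we use the bound $|\Xi(M^{-1})|\lesssim N^2$, which holds whenever $\lambda_{\min}(M)\geq\theta$ because $\|M\|\leq B\leq N$. Combining these estimates with \eqref{EqTransfer} proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{MainThm}}\label{SecMain}

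We start with \eqref{EqLower}. Fix the pairs $e_1,\ldots,e_m$, and consider the map $(g_1,\ldots,g_m)\mapsto U_m$ on $\SU(4)^m$. After right translation to the identity, the range of its differential is spanned by the vectors $\Ad(g_1\cdots g_{t-1})a$, where $a\in\mathcal{P}$ is supported in $e_t$.

Suppose that $a$ has weight one. If no earlier gate touches its qubit, the corresponding vector is $a$ itself. Otherwise, let $t'<t$ be the last gate that does. The vector then equals $\Ad(g_1\cdots g_{t'-1})\Ad(g_{t'})a$, and so lies in the span of the vectors belonging to gate $t'$. By induction, the differential has rank at most $9m+3n$ everywhere.

If $9m+3n<N$, the image of the map is $\mu$-null by Sard's theorem. There are finitely many sequences of pairs, so $\mathcal{L}(U_m)$ is singular with respect to $\mu$. This proves \eqref{EqLower}.

We turn to \eqref{EqUpper}. Choose $\eps\in(0,\frac1{10})$ with $(1+6\eps)/9<C$, and let $U$, $M$ and $Z_A$ be as in Section \ref{SecDef}. Define
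\[
\chi=\min\big\{1,\ (\lambda_{\min}(M)/\theta-1)_+\big\}.
\]
By Lemma \ref{LemmaSpan}, $\E\chi^2\to1$. The function $\chi$ is Lipschitz in the gates of the blocks. By \eqref{EqDM}, it satisfies $|\partial_{j\alpha}\chi|\lesssim1+\|M\|$ almost everywhere. On $\{\chi>0\}$ we have
\[
Z_A\chi=\ip{M^{-1}\Xi'}{A},\qquad\text{where}\quad\Xi'=\sum_{j,\alpha}(\partial_{j\alpha}\chi)\,k_{j\alpha}.
\]
By \eqref{EqFrame}, \eqref{EqLocal} and Lemma \ref{LemmaSpacer}(3),
\begin{equation}\label{EqCutoff}
\E|\Xi'|^2\lesssim B\,\E\big[\|M'\|(1+\|M\|)^2\big]\lesssim N .
\end{equation}

Condition on the spacers and on the pairs. The vector field $\chi^2Z_A$, extended by zero to $\{\chi=0\}$, is Lipschitz on a compact product of copies of $\SU(4)$. We may therefore integrate by parts. By \eqref{EqCoalesce} and \eqref{EqDiv}, every smooth $\varphi$ satisfies
\begin{align*}
\E[\chi^2\nabla_A\varphi(U)]&=\E[\chi^2Z_A(\varphi(U))]\\
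&=-\E\big[\varphi(U)(\chi^2\dv Z_A+2\chi Z_A\chi)\big]=-\E[\chi\,\varphi(U)\ip{Y}{A}],
\end{align*}
where
\[
Y=\mathbf{1}_{\chi>0}\,M^{-1}\big(\chi\,\Xi(M^{-1})+2\,\Xi'\big).
\]
On $\{\chi>0\}$ we have $\|M^{-1}\|\leq1/\theta\lesssim1$. So Lemma \ref{LemmaCost} and \eqref{EqCutoff} give $\E|Y|^2\lesssim N$.

Lemma \ref{LemmaCoup} now provides a probability measure $\nu$, and an integer $C'$ depending only on $\eps$, such that
\[
\|\mathcal{L}(U)-\nu\|_{\TV}\to0,\qquad\Ent(\nu)\leq n^{C'} .
\]
By \eqref{EqFinish}, another $n^{C'+3}$ rounds bring the law of the circuit within $o(1)$ of $\mu$ in total variation. The number of gates used in the two phases together is at most
\[
(1+5\eps+o(1))\frac N9+n^{C'+4},
\]
which is less than $C\,4^n$ for large $n$. Since the distance to $\mu$ is non-increasing in the number of gates, \eqref{EqUpper} follows. \qed

\begin{thebibliography}{99}

\bibitem{AW} R. Ahlswede and A. Winter. Strong converse for identification via quantum channels. \textit{IEEE Trans. Inform. Theory} 48, 2002.

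\bibitem{BH} T. Baer and J. Haah. Random unitary circuits with constant spectral gap. arXiv:2607.20919, 2026.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \textit{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BHH} F. Brand\~ao, A. Harrow and M. Horodecki. Local random quantum circuits are approximate polynomial-designs. \textit{Comm. Math. Phys.} 346, 2016.

\bibitem{CHHLMT} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478, 2024.

\bibitem{ELL} J. Emerson, E. Livine and S. Lloyd. Convergence conditions for random quantum circuits. \textit{Phys. Rev. A} 72, 2005.

\bibitem{EWSLC} J. Emerson, Y. Weinstein, M. Saraceno, S. Lloyd and D. Cory. Pseudo-random unitary operators for quantum information processing. \textit{Science} 302, 2003.

\bibitem{Haf} J. Haferkamp. Random quantum circuits are approximate unitary $t$-designs in depth $O(nt^{5+o(1)})$. \textit{Quantum} 6, 2022.

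\bibitem{HFKEY} J. Haferkamp, P. Faist, N. Kothakonda, J. Eisert and N. Yunger Halpern. Linear growth of quantum circuit complexity. \textit{Nature Physics} 18, 2022.

\bibitem{HL} A. Harrow and R. Low. Random quantum circuits are approximate 2-designs. \textit{Comm. Math. Phys.} 291, 2009.

\bibitem{Jia} Y. Jiang. Resolvent characteristics and quadratic mixing of Kac's walk on $SO(n)$. arXiv:2609.08018, 2026.

\bibitem{Liu} T. Liu. Kac's walk on rotation matrices mixes in $\Theta(n^2)$ steps: a proof discovered with AI. arXiv:2608.29403, 2026.

\bibitem{Mah} K. Mahler. On some inequalities for polynomials in several variables. \textit{J. London Math. Soc.} 37, 1962.

\bibitem{Mal} P. Malliavin. Stochastic calculus of variation and hypoelliptic operators. In \textit{Proc. Intern. Symp. on Stochastic Differential Equations (Kyoto, 1976)}. Wiley, 1978.

\bibitem{Oli} R. I. Oliveira. On the convergence to equilibrium of Kac's random walk on matrices. \textit{Ann. Appl. Probab.} 19, 2009.

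\bibitem{OKHH} M. Oszmaniec, M. Kotowski, M. Horodecki and N. Hunter-Jones. Saturation and recurrence of quantum complexity in random local quantum dynamics. \textit{Phys. Rev. X} 14, 2024.

\bibitem{PS17} N. S. Pillai and A. Smith. Kac's walk on $n$-sphere mixes in $n\log n$ steps. \textit{Ann. Appl. Probab.} 27, 2017.

\bibitem{PS18} N. S. Pillai and A. Smith. On the mixing time of Kac's walk and other high-dimensional Gibbs samplers with constraints. \textit{Ann. Probab.} 46, 2018.

\bibitem{PS26} N. S. Pillai and A. Smith. Kac's walk on rotation matrices mixes in $n^2\log n$ steps. arXiv:2604.23828, 2026.

\bibitem{Riv} T. J. Rivlin. \textit{Chebyshev Polynomials}. Second edition, Wiley, 1990.

\bibitem{SH} A. Sen and N. Hunter-Jones. Local random quantum circuits converge to the Porter--Thomas distribution in polynomial depth. arXiv:2610.02125, 2026.

\bibitem{SMB} V. Shende, I. Markov and S. Bullock. Minimal universal two-qubit controlled-NOT-based circuits. \textit{Phys. Rev. A} 69, 2004.

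\bibitem{Smi} A. Smith. A Gibbs sampler on the $n$-simplex. \textit{Ann. Appl. Probab.} 24, 2014.

\end{thebibliography}

\end{document}
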